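\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.6cm]{geometry}

\title{Coulomb gap and Efros--Shklovskii law as upper bound\\
for a disordered Coulomb system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pro}{\noindent {\bf Proof. }}
\newcommand{\finpro}{\hfill $\Box$\medskip}

\begin{document}

\maketitle

\begin{abstract}
We study localized electrons on $\ZZ^d$, $d=2,3$, with Coulomb repulsion,
random site energies and random neutralizing charges. We prove that the
single-particle density of states in the ground state obeys the bound
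$g(E)\leq C|E|^{d-1}$ predicted by Efros and Shklovskii. The bound persists at
temperature $T$ down to energies of order $T|\ln T|$. A gap, with a weaker
bound, is also obtained when the neutralizing charges are constant. For random
charges, the diffusion coefficient of Mott's random walk in the resulting
correlated environment is at most $C\exp(-c\beta^{1/2})$, in agreement with the
Efros--Shklovskii law. For the hopping dynamics of the interacting electrons
themselves the conductivity is at most $C\exp(-c\beta^{1/3})$, which excludes
Mott's law in three dimensions. The proofs rest on an estimate for the kinks of
the free energy as a function of the neutralizing charges.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Main results}

Let $d\in\{2,3\}$ and $\Lambda=\{1,\dots,L\}^d$. An electron configuration is
an element $n\in\{0,1\}^\Lambda$, and its energy is
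\begin{equation}
\label{eq-H}
H(n)\;=\;\sum_{x\in\Lambda}\phi_x\,n_x\;+\;\frac12\sum_{x\neq y}
\frac{(n_x-b_x)(n_y-b_y)}{|x-y|}\;.
\end{equation}
Here $\phi_x$ is the bare energy of the site $x$, measured from the Fermi
level, and $b_x$ is the neutralizing background charge. The {\it disorder}
$\omega=(\phi,b)$ will satisfy (H1) and one of (H2), (H2$'$).

\medskip

\noindent (H1) {\it The $\phi_x$ are i.i.d. with a density $\nu_1$ such that
$\nu_1^{1/3}$ is $C^1$ with compact support in $\RR$.}

\smallskip

\noindent (H2) {\it The $b_x$ are i.i.d., independent of $\phi$, with a density
$\nu_2$ such that $\nu_2^{1/3}$ is $C^1$ with compact support in $(0,1)$.}

\smallskip

\noindent (H2$'$) {\it All $b_x$ are equal to one constant in $(0,1)$.}

\medskip

\noindent Both kinds of disorder may be arbitrarily weak. For
$0<T\leq\frac12$ let $\mu(n)\propto e^{-H(n)/T}$ be the Gibbs measure. For
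$T=0$ let $\mu$ be the point mass at the minimizer of $H$, which is almost
surely unique. We write $\PP$ for the joint law of $(\omega,n)$ and $\EE$ for
its expectation. The {\it single-particle energies} are
$$
E_x\;=\;\phi_x+V_x\;,\qquad V_x\;=\;\sum_{y\neq x}\frac{n_y-b_y}{|x-y|}\;,
$$
so that changing the occupation of $x$ costs $(1-2n_x)E_x$. The {\it density of
states} $g_{L,T}$ is the probability density of $E_x$ under $\PP$, averaged over
$x\in\Lambda$. Set $\eps_T=T\ln(2/T)$ and $\eps_0=0$. The constants $C,c>0$ in
the theorems depend only on the law of $(\phi_x,b_x)$.

\begin{theo}
\label{theo-gap}
{\rm (i)} Assume {\rm (H1)} and {\rm (H2)}. For all $L$, all
$T\in[0,\frac12]$ and all $E\in\RR$,
\begin{equation}
\label{eq-gap}
g_{L,T}(E)\;\leq\;C\,\max\bigl\{|E|\,,\,\eps_T\,,\,L^{-1}\bigr\}^{d-1}\;.
\end{equation}

\noindent {\rm (ii)} Assume {\rm (H1)} and {\rm (H2$'$)}. For
$0<|E|\leq\frac12$,
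$$
\limsup_{L\to\infty}\;g_{L,0}(E)\;\leq\;
\begin{cases}
C\,|E|^{1/7} & \text{ if } d=3\;,\\
C\,\bigl|\ln|E|\bigr|^{-1/2} & \text{ if } d=2\;.
\end{cases}
$$
\end{theo}

Transport at inverse temperature $\beta\geq2$ will be described in two ways. The
first is the random walk of \cite{FSS}, with the independent energy marks
replaced by the $E_x$. Extend the field $\xi=(n_x,E_x)_{x\in\Lambda}$ by zero to
$\ZZ^d$ and move a uniformly chosen site of $\Lambda$ to the origin. By
Lemma~\ref{lem-pot} below the resulting laws are tight as $L\to\infty$. Let
$\Pp_T$ be any limit point. It is invariant under the shifts $S_x$,
$x\in\ZZ^d$. Following \cite{SE}, the activation energy of a pair of sites is
$$
\Delta_{x,y}\;=\;\Delta_{y,x}\;=\;
\begin{cases}
\max\{|E_x|,|E_y|\} & \text{ if } n_x=n_y\;,\\
\bigl(E_y-E_x-|x-y|^{-1}\bigr)^+ & \text{ if } n_x=1,\;n_y=0\;.
\end{cases}
$$
Let $X_t$ be the random walk on $\ZZ^d$, started at $0$, with symmetric and
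translation covariant rates
\begin{equation}
\label{eq-rates}
c_{x,y}(\xi)\;\leq\;\exp\bigl(-|x-y|-\beta\Delta_{x,y}\bigr)\;.
\end{equation}
The rates $\exp(-|x-y|-\beta(|E_x-E_y|+|E_x|+|E_y|))$ of \cite{FSS} satisfy
(\ref{eq-rates}). The diffusion coefficient $D$ is the upper limit, as
$t\to\infty$, of the mean of $|X_t|^2/t$ over the walk and over $\Pp_T$.

The second description involves no mean field approximation. Let $T=1/\beta$.
An electron at $x\in\Lambda$ hops to an empty site $y\in\Lambda$ with rate
$e^{-|x-y|}\min\{1,e^{-\beta\,\delta H}\}$, where $\delta H$ is the change of
(\ref{eq-H}) caused by the move. The faces $x^{(1)}=1$ and $x^{(1)}=L$ are in
contact with electrodes: each of their sites gains or loses an electron with
rate $\min\{1,e^{-\beta\,\delta H}\}$. This Markov chain is reversible w.r.t.
$\mu$. Start it from $\mu$, and let $N_t$ be the net number of electrons
received from the left electrode up to time $t$. For fixed disorder, the
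conductivity is given by the Green--Kubo formula
$$
\sigma_L\;=\;\beta\,L^{2-d}\,\lim_{t\to\infty}\frac{{\rm Var}(N_t)}{2t}\;.
$$

\begin{theo}
\label{theo-ES}
Assume {\rm (H1)} and {\rm (H2)}, and let $\beta\geq2$.

\smallskip

\noindent {\rm (i)} For every $T\in[0,1/\beta]$ and every limit point $\Pp_T$,
\begin{equation}
\label{eq-ES}
D\;\leq\;C\exp\bigl(-c\,\beta^{1/2}\bigr)\;.
\end{equation}

\noindent {\rm (ii)} The conductivity of the interacting electrons satisfies
$$
\limsup_{L\to\infty}\;\EE(\sigma_L)\;\leq\;C\exp\bigl(-c\,\beta^{1/3}\bigr)\;.
$$
\end{theo}

The exponents $d-1$ in (\ref{eq-gap}) and $1/2$ in (\ref{eq-ES}) are those
predicted in \cite{ES}. The bounds in the second parts of the two theorems are
not expected to be optimal. No lower bound on $g_{L,T}$, $D$ or $\sigma_L$ is
proven here.

\subsection{Physical discussion}

For non-interacting localized electrons, Mott's law gives a hopping conductivity
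of order $\exp(-c\beta^{1/(d+1)})$. More generally, a density of states
$|E|^\alpha$ leads to the exponent $(\alpha+1)/(\alpha+1+d)$. For independent
energies this is now well understood. Faggionato, Schulz-Baldes and Spehner
\cite{FSS} proved the lower bound, and Faggionato and Mathieu \cite{FM} the upper
bound. For Poisson sites, Faggionato \cite{Fag} identified the constant with the
percolation value of \cite{AHL}, using crossing estimates obtained with Hartarsky
\cite{FH}. In all of these works the repulsion between electrons enters only
through the choice of $\alpha$.

That the repulsion depletes the states near the Fermi level was suggested by
Pollak \cite{Pol}. Efros and Shklovskii \cite{ES} predicted the {\it Coulomb gap}
$g(E)\lesssim|E|^{d-1}$ and deduced that Mott's exponent must be replaced by
$1/2$. In the ground state, moving an electron from $x$ to an empty site $y$
cannot lower the energy, so $E_y-E_x\geq1/|x-y|$. Hence an occupied and an empty
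site with energies in $[-\eps,\eps]$ are at least $1/(2\eps)$ apart. This
suggests that such sites have density $O(\eps^d)$. The argument is not a proof,
since it puts no restriction on two sites with the same occupation, and these
could form dense clusters. We refer to \cite{SE,POF,MW} for the physics
literature. We know of no earlier proof that $g$ vanishes at the Fermi level.
Efros \cite{Efr} argued that for $d=3$ it is in fact much smaller than $E^2$ at
very low energy, so a lower bound matching (\ref{eq-gap}) is not expected there.

Hypothesis (H2) reflects the fact that in a compensated semiconductor the
neutralizing charge is carried by randomly placed impurities. Continuous random
background charges are also customary for granular conductors \cite{ZS}.
Hypothesis (H2$'$) gives the lattice model of \cite{Efr}, in which the background
is replaced by its average. Point-like acceptors are not covered.

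Two difficulties stand between the gap and the conductivity. First, the $E_x$ are
strongly correlated and no mixing property of $\Pp_T$ is available, so
Theorem~\ref{theo-ES}(i) does not follow from (\ref{eq-gap}) and \cite{FM}.
Second, a hop may become cheap after other electrons have moved, and it has long
been debated whether such processes bypass the gap and restore Mott's law
\cite{POF}. Since $1/3>1/4$, Theorem~\ref{theo-ES}(ii) shows that for $d=3$
sequences of single hops, however correlated, cannot restore it.

\subsection{Overview}

We do not use the pair inequality of \cite{ES}. Consider a cube of side $\rho$
and add to its background a total charge $\rho w$, spread uniformly, with
$w\in[0,1]$. This hardly changes the law of the disorder, and it shifts the bare
energies in the cube by an amount of order $w$. The potential $V$ is bounded, so
the electrons respond with a charge of order at most $\rho$, which is the
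capacitance of the cube. Now a site with $|E_x|\leq\eps$ forces a response of
order one when $w$ varies by $O(\eps)$. In other words, it produces a kink in
the free energy. There is room for only $O(\rho)$ kinks, so the cube contains
such a site with probability $O(\eps\rho)$. For independent energies the
probability would be of order $\eps\rho^d$.

Section~\ref{sec-kinks} proves a version of this estimate for many cubes. It
plays the role of the bounds of Wegner \cite{Weg} and Minami \cite{Min} for
random operators. The idea of controlling a contact set by its image under the
gradient is that of Aleksandrov's maximum principle \cite{Gut}, and the use of
convexity in the disorder is in the spirit of \cite{AW}. Section~\ref{sec-res}
turns the estimate into a product bound for low-energy excitations, which
replaces independence. Theorem~\ref{theo-gap} is proven in
Section~\ref{sec-dos} and Theorem~\ref{theo-ES} in Section~\ref{sec-perc}. The
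bound on the potential is proven in Appendix~\ref{app-pot}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kinks of the free energy}
\label{sec-kinks}

Hypotheses (H1) and (H2) are in force unless stated otherwise. Estimates in
finite volume are proven for $T>0$, uniformly in $T$, and extend to $T=0$ by
letting $T\downarrow0$. A {\it box} of side $\rho$ is a translate of
$\{1,\dots,\rho\}^d$ contained in $\Lambda$, and $B(z,R)$ is a closed Euclidean
ball. Let $J_{x,y}=1/|x-y|$ for $x\neq y$ and $J_{x,x}=0$, so that $V=J(n-b)$.
The scalar product of $\RR^\Lambda$ is $\langle\cdot,\cdot\rangle$, and $n^F$ is
the configuration $n$ with the occupations in $F\subset\Lambda$ reversed.

\subsection{Screening and probes}

The following bound holds for each fixed disorder.

\begin{lemma}
\label{lem-pot}
Suppose that $|\phi_x|\leq W$ and $\kappa\leq b_x\leq1-\kappa$ for all $x$, where
$\kappa>0$. Then $\mu(e^{|V_x|})\leq C(W,\kappa)$ for all $L$, all $x\in\Lambda$
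and $0<T\leq\frac12$.
\end{lemma}

Let $Q_1,\dots,Q_j$ be disjoint boxes with sides $\rho_1,\dots,\rho_j$. For
$w\in\RR^j$ define a disorder $\omega^w$ as follows. If $\rho_a\geq2$, add
$w_af_a$ to $b$, where $f_a=\rho_a^{1-d}{\bf 1}_{Q_a}$, and set $u_a=Jf_a$. If
$Q_a=\{x\}$, subtract $w_a$ from $\phi_x$ and set $u_a={\bf 1}_{\{x\}}$. In both
cases
\begin{equation}
\label{eq-u}
0\leq u_a\leq C\;,\qquad u_a\geq\frac12\;\text{ on }Q_a\;,\qquad
u_a(z)\leq\frac{2(\rho_a-1)}{\dist(z,Q_a)}\;\text{ for }z\notin Q_a\;.
\end{equation}
Let $U_w=\sum_aw_au_a$. Up to a term independent of $n$, the energy for the
disorder $\omega^w$ is $H(n)-\langle U_w,n\rangle$. Therefore the convex function
$$
\Psi_\omega(h)\;=\;T\ln\mu\bigl(e^{\langle U_h,n\rangle/T}\bigr)\;,\qquad
h\in\RR^j\;,
$$
satisfies $\Psi_{\omega^w}(h)=\Psi_\omega(w+h)-\Psi_\omega(w)$. We also set
$\Gamma_a=1+\max_{Q_a}\sum_{a'}u_{a'}$.

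\subsection{The probability of a kink}

Given $\theta\in(0,1]^j$ and $\eta>0$, say that $\omega$ has a
$(\theta,\eta)$-{\it kink} if there is $p\in\RR^j$ such that
\begin{equation}
\label{eq-kink}
\Psi_\omega(h)\;\geq\;p\cdot h+\|h\|_\theta-\eta\qquad\forall\;h\in\RR^j\;,
\qquad\text{where }\;\|h\|_\theta=\sum_a\theta_a|h_a|\;.
\end{equation}

\begin{prop}
\label{prop-kink}
With a constant independent of $j$ and of the boxes,
$$
\PP\bigl(\omega\text{ has a }(\theta,\eta)\text{-kink}\bigr)\;\leq\;
\prod_{a=1}^j\frac{C\,\Gamma_a\,\rho_a\,\eta}{j\,\theta_a^2}\;.
$$
\end{prop}

\pro We may assume $\eta\leq j$. Let $\Aa$ be the set of $\omega$ in the support
of the disorder which have a kink.

\smallskip

\noindent {\it Step 1: averaging over $w$.} Let $P_a$ be the joint density of the
variables moved by $w_a$, and $\partial_a$ the derivative along this motion. The
integrals $\int(\nu_i')^2/\nu_i$ are finite by (H1) and (H2). If $\rho_a\geq2$,
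then $\partial_aP_a/P_a$ is a sum of independent centered variables, with total
variance $C\langle f_a,f_a\rangle=C\rho_a^{2-d}\leq C$. Thus
$\int|\partial_aP_a|\leq C$, and the same is true if $\rho_a=1$. Moreover
$$
P_a(\omega)\;\leq\;\int_0^1dt\,\bigl(P_a+|\partial_aP_a|\bigr)(\omega^{-te_a})\;.
$$
Multiply over $a$, integrate over $\Aa$ and change variables. This gives
\begin{equation}
\label{eq-average}
\PP(\Aa)\;\leq\;C^j\,\sup_\omega\,{\rm Vol}(A_\omega)\;,\qquad
A_\omega=\{w\in[0,1]^j\,:\,\omega^w\in\Aa\}\;.
\end{equation}
Fix $\omega$ and write $\Psi=\Psi_\omega$. Each $w\in A_\omega$ has a slope
$p(w)$ such that
\begin{equation}
\label{eq-contact}
\Psi(w+h)-\Psi(w)\;\geq\;p(w)\cdot h+\|h\|_\theta-\eta\qquad\forall\;h\;.
\end{equation}

\noindent {\it Step 2: the range of the slopes.} If $\rho_a\geq2$, then
$$
\frac{\partial\Psi}{\partial w_a}(w)\;=\;\bar p_a+\langle f_a,\bar V^w\rangle
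+\sum_{a':\,\rho_{a'}\geq2}w_{a'}\langle f_a,u_{a'}\rangle\;,\qquad
\bar p_a=\langle f_a,Jb\rangle\;,
$$
where $\bar V^w$ is the Gibbs average of the potential for the disorder
$\omega^w$. If $\rho_a=1$, the derivative lies in $[0,1]$ and we set
$\bar p_a=0$. Let $\kappa>0$ be such that $\nu_2$ is supported in
$[2\kappa,1-2\kappa]$. By Lemma~\ref{lem-pot},
$|\partial\Psi/\partial w_a-\bar p_a|\leq C\Gamma_a\rho_a$ at all points within
sup-distance $\kappa$ of $A_\omega$. Inserting $h_a=\pm\kappa/(\Gamma_a\rho_a)$ in
(\ref{eq-contact}) gives
$$
\sum_a\frac{|p_a(w)-\bar p_a|}{\Gamma_a\rho_a}\;\leq\;Cj\;,\qquad w\in A_\omega\;.
$$
Partition $\RR^j$ into rectangular cells with sides $\theta_1,\dots,\theta_j$.
The cells containing a slope lie in the set just described, with $C$ replaced by
$C+1$. Comparing volumes, their number is at most
$\prod_a(C\Gamma_a\rho_a/\theta_a)$.

\smallskip

\noindent {\it Step 3: points with slopes in the same cell.} Let $p(w)$ and
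$p(w')$ lie in one cell, and put $h=w'-w$. Adding (\ref{eq-contact}) for $(w,h)$
and for $(w',-h)$, we get
$$
0\;\geq\;(p(w)-p(w'))\cdot h+2\|h\|_\theta-2\eta\;\geq\;\|h\|_\theta-2\eta\;.
$$
So the points of $A_\omega$ belonging to one cell lie in a set of volume
$(4\eta)^j/(j!\prod_a\theta_a)$. Together with Step 2 and (\ref{eq-average}) this
proves the claim. \finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bound on simultaneous resonances}
\label{sec-res}

Fix an integer $m$. A {\it frame} of side $\rho$ in a set $\Omega\subset\Lambda$
is a family of $m$ disjoint boxes $Q_1,\dots,Q_m\subset\Omega$ of side $\rho$. It
is $\eps$-{\it resonant} in the configuration $n$ if there are disjoint sets
$F_1,\dots,F_m\subset\Omega$, each of one or two sites, and points
$x_a\in F_a\cap Q_a$ such that for every $a$:

\smallskip

\noindent (R1) $H(n^{F_a})-H(n)\leq\eps$;

\noindent (R2) all points of $F_1\cup\dots\cup F_m$ other than $x_a$ are at
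distance at least $40m(\rho-1)$ from $Q_a$.

\begin{prop}
\label{prop-res}
Let $0<\eps\leq1$ and $\eps\geq\eps_T$. Let
$\Omega_1,\dots,\Omega_G\subset\Lambda$ have diameters at most $200/\eps$ and
satisfy
\begin{equation}
\label{eq-sparse}
\sum_{k'\neq k}\frac1{\dist(\Omega_k,\Omega_{k'})}\;\leq\;\eps\;,\qquad
k=1,\dots,G\;.
\end{equation}
Given a frame of side $r_k$ in each $\Omega_k$, the probability that all of them
are $\eps$-resonant is at most $\prod_k(C_m\,\eps\,r_k)^m$.
\end{prop}

\pro Frames with $r_k>1/(40m\eps)$ may be discarded, by taking $C_m\geq40m$. We
use the $j=mG$ boxes of the remaining frames as probes. By (\ref{eq-u}) and
(\ref{eq-sparse}), $\Gamma_a\leq C_m$.

Fix $\omega$, and let $\Rr$ be the set of configurations in which all frames are
resonant. For each $n\in\Rr$ choose sets $F_a$ as above and define the linear forms
$\ell_a(n,h)=\langle U_h,n^{F_a}-n\rangle$. We have $u_a(x_a)\geq\frac12$. The
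sum of $u_a$ over all other points of $F_1\cup\dots\cup F_j$ is at most
$\frac15$: the frame of $Q_a$ contributes at most $\frac1{10}$ by (R2), and the
other frames at most $\frac1{10}$ by (\ref{eq-sparse}). Hence
\begin{equation}
\label{eq-dom}
\sum_a|\ell_a(n,h)|\;\geq\;\frac14\sum_a|h_a|\;.
\end{equation}

Fix $h$ and a set $I$ containing one index from each frame. For $n\in\Rr$ let
$\tau(n)$ be obtained by reversing those $F_a$, $a\in I$, for which
$\ell_a(n,h)>0$. By (R1) and (\ref{eq-sparse}), $H(\tau(n))\leq H(n)+3G\eps$. The
map $\tau$ is at most $(C/\eps)^{6G}$-to-one, and $T\ln(C/\eps)\leq C'\eps$
because $\eps\geq\eps_T$. Restricting the Gibbs average to $\tau(\Rr)$ therefore
gives
$$
e^{\Psi_\omega(h)/T}\;\geq\;e^{-CG\eps/T}\sum_{n\in\Rr}\mu(n)\,
\exp\frac1T\Bigl(\langle U_h,n\rangle+\sum_{a\in I}\ell_a(n,h)^+\Bigr)\;.
$$
Suppose that $\mu(\Rr)\geq e^{-s}$. Apply Jensen's inequality to
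$\mu(\,\cdot\,|\Rr)$ and then average over $I$:
$$
\Psi_\omega(h)\;\geq\;\mu\Bigl(\langle U_h,n\rangle+\frac1m\sum_a\ell_a(n,h)^+
\,\Big|\,\Rr\Bigr)-CG\eps-Ts\;.
$$
Since $\ell^+=\frac12\ell+\frac12|\ell|$, it follows from (\ref{eq-dom}) that
$\omega$ has a kink with $\theta_a=1/(8m)$ and $\eta=C\eps(j+s)$. By
Proposition~\ref{prop-kink},
$$
\EE\bigl(\mu(\Rr)\bigr)\;=\;\int_0^\infty ds\,e^{-s}\,
\PP\bigl(\mu(\Rr)\geq e^{-s}\bigr)\;\leq\;
\prod_a(C_m\eps\rho_a)\int_0^\infty ds\,e^{-s}\Bigl(1+\frac sj\Bigr)^j\;.
$$
The last integral is at most $2^{j+1}$, as $1+t\leq2e^{t/2}$. \finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The density of states}
\label{sec-dos}

For a box $Q$ let $S(Q,\eps)$ be the number of $x\in Q$ with $|E_x|\leq\eps$. We
call $Q$ {\it active} at energy $\eps$ if $S(Q,\eps)\geq1$.

\subsection{Moving energies away from the Fermi level}

Fix a configuration $n$. To {\it push} the site $x$ by $t\geq0$ means to replace
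$\phi_x$ by $\phi_x+(1-2n_x)t$. This adds $t$ to $(1-2n_x)E_x$, leaves the other
$E_y$ unchanged, and does not decrease $\mu(n)$. The next lemma does not use (H2).

\begin{lemma}
\label{lem-push}
{\rm (i)} One has $g_{L,T}\leq C$ and, for $|E|\leq\eps$,
$$
g_{L,T}(E)\;\leq\;\frac{C}{\eps L^d}\,\EE\bigl(S(\Lambda,2\eps)\bigr)+C\eps^3\;.
$$

\noindent {\rm (ii)} For $x\neq y$,
$\PP(|E_x|\leq\eps,\,|E_y|\leq\eps)\leq C\eps^2$.

\smallskip

\noindent {\rm (iii)} For a box $Q$ of side $\rho$, an even $k\geq2$ and an integer
$s\geq1$,
$$
\PP\Bigl(S\bigl(Q,\tfrac1{k\rho}\bigr)\geq2s\Bigr)\;\leq\;
\PP\Bigl(S\bigl(Q,\tfrac1\rho\bigr)>\tfrac{ks}{100}\Bigr)+C\,2^{-s}\;.
$$
\end{lemma}

\pro (i) The density of $E_x$ at $E$ is the disorder average of
$$
\sum_n\nu_1(E-V_x(n))\;\mu(n)\big|_{\phi_x=E-V_x(n)}\;.
$$
The conditional probability $\mu(n\,|\,n_x)$ bounds $\mu(n)$, does not depend on
$\phi_x$, and sums to $2$ over $n$. This gives $g_{L,T}\leq C$. By (H1),
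$\nu_1(v)\leq4\nu_1(v')+C|v-v'|^3$. Now push $x$ by $t$ in each term, and average
over $t\in[0,\eps]$.

(ii) In the same way, $\mu(n)\leq\mu(n\,|\,n_x,n_y)$ shows that $(E_x,E_y)$ has a
density bounded by $4\|\nu_1\|_\infty^2$.

(iii) Let $\lambda$ be the Lipschitz constant of $\nu_1^{1/3}$, and call $x$
regular if $\nu_1^{1/3}(\phi_x)\geq2\lambda/\rho$. Sites are irregular
independently, with probability at most $C\rho^{-3}\leq C/|Q|$. So $Q$ has $s$ or
more irregular sites with probability at most $C2^{-s}$.

Put $\eps=1/(k\rho)$ and $K=\lfloor ks/100\rfloor$. For $X\subset Q$ with $|X|=s$,
let $\Aa_X'$ be the event that $S(Q,1/\rho)\leq K$ and $|E_x|\leq1/\rho$ on $X$.
Let $\Aa_X\subset\Aa_X'$ be the event that, in addition, all $x\in X$ are regular
and have $|E_x|<\eps$. For $i\in\{0,\dots,\frac k2-1\}^X$ push each $x\in X$ by
$2i_x\eps$. For fixed $n$ this is a translation of $\phi$, and on $\Aa_X$ it lowers
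the joint density of $(\omega,n)$ by a factor of at most $8^s$. The $(k/2)^s$
images of $\Aa_X$ are disjoint subsets of $\Aa_X'$. Hence
$$
\sum_X\PP(\Aa_X)\;\leq\;\Bigl(\frac{16}k\Bigr)^s\sum_X\PP(\Aa_X')
\;\leq\;\Bigl(\frac{16}k\Bigr)^s\binom Ks\;\leq\;
\Bigl(\frac{16\,e}{100}\Bigr)^s\;\leq\;2^{-s}\;,
$$
and (iii) follows. \finpro

\subsection{Proof of Theorem~\ref{theo-gap}(i)}

In this subsection $r$ is a power of $2$ with $r\leq\min\{L,1/\eps_T\}$, and $Q$ is
a box of side $r$. Activity refers to the energy $1/r$.

\begin{lemma}
\label{lem-active}
Let $k\leq r$ be a power of $2$, and divide $Q$ into boxes of side $r/k$. For every
$A>0$, the probability that at least $\sqrt k$ of them are active is at most
$C_Ak^{-A}$.
\end{lemma}

\pro Fix $m>d+12A$ and a power of two $K$ with $K^{1/4}\geq m(100m)^3$. We may
assume $k\geq K^{12}$. Let $I$ be the least integer with $K^I\geq k^{11/12}$, so
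that $K^I\leq k$. Consider the nested partitions of $Q$ into boxes of sides
$K^ir/k$, $0\leq i\leq I$. The coarsest one has at most $k^{d/12}\leq k^{1/4}$
boxes. If every box had fewer than $K^{1/4}$ active children, the finest partition
would have fewer than $\sqrt k$ active boxes.

So, on the event in question, some box has at least $K^{1/4}$ active children, of
side $\rho\leq rk^{-1/12}$. Among them one can select $m$ at mutual distance at
least $40m\rho$. These form a $1/r$-resonant frame, each $F_a$ being a single site.
For given $\rho$ there are at most $C_m(r/\rho)^d$ frames of this kind.
Proposition~\ref{prop-res} with $G=1$ bounds the probability by
$C_m\sum_\rho(\rho/r)^{m-d}\leq C_m'k^{-A}$. \finpro

The next statement excludes the clusters left open by the argument of \cite{ES}.

\begin{prop}
\label{prop-tail}
For every $A>0$ and all $k\geq1$, $\;\PP(S(Q,1/r)>k)\leq C_Ak^{-A}$.
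\end{prop}

\pro Let $A\geq8$. Let $t(r,k)$ be the maximum of this probability over the boxes
of side $r$, and $M=\sup_{r,k}k^At(r,k)$. Since $t(r,k)=0$ for $k\geq r^d$, $M$ is
finite. If $r<k<r^d$, Lemma~\ref{lem-active} applied to boxes of side $1$ gives
$t(r,k)\leq C_{3A}r^{-3A}\leq C_{3A}k^{-A}$.

Now let $k$ be a power of $2$ with $4\leq k\leq r$, and suppose $S(Q,1/r)>k$. Either
at least $\sqrt k$ boxes of side $r/k$ are active, or one of them contains more than
$\sqrt k$ sites with $|E_x|\leq1/r$. By Lemma~\ref{lem-active} and
Lemma~\ref{lem-push}(iii) with $s=\lfloor\sqrt k/2\rfloor$,
$$
k^At(r,k)\;\leq\;C_A+k^{A+3}\,t\bigl(r/k\,,\,k^{3/2}/400\bigr)
\;\leq\;C_A+400^A\,k^{3-A/2}\,M\;,
$$
provided $k^{3/2}\geq400$. The coefficient of $M$ is less than $2^{-A-1}$ once
$k\geq k_0(A)$. As $t(r,k)$ decreases in $k$, we obtain $M\leq C_A'+M/2$. \finpro

Let $\eps=\max\{|E|,\eps_T,1/L\}$. As $g_{L,T}$ is bounded, we may assume
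$\eps<\frac14$. Choose $r$ with $2\eps\leq1/r<4\eps$ and cover $\Lambda$ by at most
$(2L/r)^d$ boxes of side $r$. Proposition~\ref{prop-tail} yields
$\EE(S(\Lambda,2\eps))\leq C\eps^dL^d$, and Lemma~\ref{lem-push}(i) gives
(\ref{eq-gap}). \finpro

\subsection{Proof of Theorem~\ref{theo-gap}(ii)}

Here $T=0$, the background is constant, and only $\phi$ can be moved. Let $\eps$ be
small, let $Q$ be a box of side $\rho\geq2$, and let $Q^+\supset Q$ be a box of side
$K\rho$. Put
$$
f\;=\;\rho\Bigl(\frac{{\bf 1}_Q}{|Q|}-\frac{{\bf 1}_{Q^+}}{|Q^+|}\Bigr)\;,\qquad
u\;=\;Jf\;.
$$
Fix the integer $K$ so large that $u\geq\frac12-C/K\geq\frac14$ on $Q$. Since $f$
has total charge zero, $|u(z)|\leq C\min\{1,\rho^2/\dist(z,Q)^2\}$, and so
$\langle u,u\rangle\leq C\rho^d$.

Let $Y(\phi)$ be the value of $\langle f,V\rangle=\langle u,n-b\rangle$ in the
ground state. It equals $\rho$ times the difference of the averages of $V$ over $Q$
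and $Q^+$. By Lemma~\ref{lem-pot}, $|Y|\leq C\rho$ for all $\phi$ used below. Write
$\EE(Y^2)=\rho^2s_Q^2$.

The function $w\mapsto Y(\phi-wu)$ is nondecreasing. Suppose that the ground state
$n$ has an empty site $x\in Q$ with $E_x\leq\eps$, and let $n'$ be the ground state
for $w=8\eps$. Comparing $n'$ with $n^{\{x\}}$ and using $H(n')\geq H(n)$, we find
$\langle u,n'-n\rangle\geq\frac18$. Occupied sites are treated with $w=-8\eps$. Thus
$$
\PP\bigl(S(Q,\eps)\geq1\bigr)\;\leq\;
8\,\EE\bigl(Y(\phi-8\eps u)-Y(\phi+8\eps u)\bigr)\;.
$$
Let $P_w$ be the density of $\phi-wu$ and $\delta=\sqrt{P_w}-\sqrt{P_0}$. As in Step
1 of Proposition~\ref{prop-kink}, the derivative of $\sqrt{P_w}$ in $w$ has squared
$L^2$-norm $C\langle u,u\rangle$, so that $\int\delta^2\leq Cw^2\rho^d$. From
$P_w-P_0=2\sqrt{P_0}\,\delta+\delta^2$ and the Cauchy--Schwarz inequality,
$$
\PP\bigl(S(Q,\eps)\geq1\bigr)\;\leq\;C\eps\rho^{1+d/2}s_Q+C\eps^2\rho^{d+1}\;.
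$$
Since $S\leq{\bf 1}(S\geq1)+S(S-1)$, Lemma~\ref{lem-push}(ii) now gives
\begin{equation}
\label{eq-const}
\frac{\EE\bigl(S(Q,\eps)\bigr)}{\eps\,|Q|}\;\leq\;
C\bigl(\rho^{1-d/2}s_Q+\eps\rho^d\bigr)\;.
\end{equation}

Up to a boundary layer which is negligible as $L\to\infty$, tile $\Lambda$ by nested
boxes of sides $K^i\leq1/\eps$, and let $Q^+$ be the parent of $Q$. If $d=3$, take
$\rho$ of order $\eps^{-2/7}$. As $s_Q\leq C$, the r.h.s. of (\ref{eq-const}) is at
most $C\eps^{1/7}$.

If $d=2$, note that the averages of $V$ over the nested partitions form a bounded
martingale. Hence the spatial means of $s_Q^2$, summed over all scales, are at most
$C$. So there is a scale $K\leq\rho\leq\eps^{-1/4}$ at which the mean of $s_Q$ is at
most $C|\ln\eps|^{-1/2}$. In both cases Lemma~\ref{lem-push}(i) completes the proof.
\finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Percolation estimates}
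\label{sec-perc}

Both parts of Theorem~\ref{theo-ES} are proven by showing that the pairs of sites
with rate larger than $e^{-\zeta}$ form small clusters. As in \cite{FM}, these
clusters then provide a test function. We use the following standard bound (see
\cite{DFGW}). Consider a stationary reversible Markov jump process, and attach to
each jump an increment which changes sign when the jump is reversed. If $Y_t$ is the
sum of the increments up to time $t$, then
\begin{equation}
\label{eq-var}
{\rm Var}(Y_t)\;\leq\;t\times(\text{mean sum of the squared increments per unit
time})\;.
\end{equation}
Indeed, $Y_t$ is half the difference of a forward and a backward martingale, each of
which has the r.h.s. as its variance. For bounded $\beta$ the theorem follows from
(\ref{eq-var}) with a linear test function, so we take $\beta$ large.

\subsection{Trees of crossed balls}

Suppose that some pairs of sites have been declared {\it links}. The following
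multiscale description of paths is of the kind used in \cite{Gou,Rat}. Let
$R_i=20^i$, $i\geq0$. A {\it node} of level $i$ is a point $z\in R_i\ZZ^d$, and its
{\it region} is $B(z,4R_i)$. It is {\it crossed} if a path of links joins $B(z,R_i)$
to the complement of $B(z,3R_i)$. It is {\it terminal} if a link of length at least
$R_i/20$ has an endpoint in $B(z,3R_i)$. Crossed nodes of level $i\leq1$ are terminal.

Suppose that $z$ is crossed and not terminal. The crossing path has two vertices whose
distances from $z$ are within $R_{i-1}$ of $\frac32R_i$ and of $\frac52R_i$. The nodes
of level $i-1$ nearest to them are crossed, and we call them the {\it children} of
$z$. Their regions lie in $B(z,2.8R_i)$ and are at distance at least $0.4R_i$ from each
other. Iterating, one obtains binary trees of crossed nodes. For a given root, at most
$C^j$ trees with $j$ leaves can arise.

For each power of two $\rho\leq L$ we fix a covering of $\Lambda$ by boxes of side
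$\rho$ in which no site is covered more than $2^d$ times. All boxes below are taken
from these coverings.

\subsection{Proof of Theorem~\ref{theo-ES}(i)}

Let $\zeta=c_0\beta^{1/2}$ and $\eps=\zeta/\beta$, with $c_0$ small. Then
$\eps\zeta=c_0^2$, and $\eps\geq\eps_T$ for large $\beta$. Call $\{x,y\}$ a link if
$|x-y|<\zeta$ and $\Delta_{x,y}<\eps$. For every link, one of the sets $\{x\}$,
$\{x,y\}$ satisfies (R1). We first work in $\Lambda$, with frames of $m=4$ boxes.

\begin{lemma}
\label{lem-path}
Every path of links of diameter at least $40\zeta$ yields an $\eps$-resonant frame of
some side $\rho\leq\zeta$ and of diameter at most $C\rho$, with all sets $F_a$ on the
path.
\end{lemma}

\pro Call $\ell$ admissible if some subpath has diameter at least $40\ell$ and only
links of length at most $\ell$. Then $\zeta$ is admissible, and no $\ell<1$ is. Choose
an admissible $\ell\leq\zeta$ such that $\ell/40$ is not.

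The corresponding subpath has a vertex $z$ from which it reaches distance $40\ell$. For
$a=1,\dots,4$ it contains a piece of diameter at least $2\ell$ inside the shell
$\{(8a-6)\ell\leq|y-z|\leq(8a-2)\ell\}$. This piece must contain a link $\{x_a,y_a\}$
longer than $\ell/40$. Let $\rho$ be the largest power of two with
$200(\rho-1)\leq\ell/40$, and let $Q_a$ be a box of side $\rho$ containing $x_a$. The
eight endpoints are more than $\ell/40$ apart, so (R2) holds. Finally
$\rho\leq\ell\leq C\rho$. \finpro

Let $i_0$ be such that $1/\eps\leq R_{i_0}<20/\eps$. For small $c_0$ we have
$R_{i_0}\geq40\zeta$, so no node of level $i\geq i_0$ is terminal. A crossed node of
level $i_0+k$ is therefore the root of a tree with $2^k$ crossed leaves of level $i_0$.
The regions of the leaves satisfy (\ref{eq-sparse}), because
$$
\sum_{i\geq1}\frac{2^{i-1}}{0.4\,R_{i_0+i}}\;\leq\;\frac1{R_{i_0}}\;\leq\;\eps\;.
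$$
By Lemma~\ref{lem-path} each region contains a resonant frame. For given side $\rho$
there are at most $C(\eps\rho)^{-d}$ choices for it. By Proposition~\ref{prop-res}, the
node is crossed with probability at most
$$
\Bigl(C\sum_{\rho\leq\zeta}(\eps\rho)^{4-d}\Bigr)^{2^k}\;\leq\;
(C'\eps\zeta)^{2^k}\;\leq\;e^{-2^k}\;,
$$
where $\rho$ runs over the powers of two, and $c_0$ is now fixed small enough.

This bound is uniform in $L$ and in the position of the grids. Links are defined by
strict inequalities, so being crossed is an open condition on $\xi$, and the bound passes
to $\Pp_T$. Hence the cluster of the origin is finite, and its squared diameter has mean
at most $C\eps^{-2}$.

Let $f(\xi)\in\ZZ^d$ be the lexicographically smallest point of this cluster. The process
$$
Y_t\;=\;X_t+f(S_{X_t}\xi)-f(\xi)
$$
does not move when the walk jumps along a link. For every other pair,
$c_{x,y}\leq e^{-\zeta/2-|x-y|/2}$. The environment seen from the walker is stationary and
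reversible under $\Pp_T$. By (\ref{eq-var}), the mean of $|Y_t|^2$ is at most
$$
Ct\sum_xe^{-\zeta/2-|x|/2}\bigl(|x|^2+\eps^{-2}\bigr)\;\leq\;C't\,\beta\,e^{-\zeta/2}\;.
$$
Since $X_t-Y_t$ is bounded in $L^2$ uniformly in $t$, this proves (\ref{eq-ES}). \finpro

\subsection{Proof of Theorem~\ref{theo-ES}(ii)}

Now $T=1/\beta$ and $\zeta=c_0\beta^{1/3}$, with a new small constant $c_0$. The mean number
of hops from $x$ to $y$ per unit time is
$$
\gamma_{x,y}\;=\;\gamma_{y,x}\;=\;e^{-|x-y|}\sum_{n:\,n_x=1,\,n_y=0}
\min\bigl\{\mu(n),\mu(n^{\{x,y\}})\bigr\}\;.
$$
Call $\{x,y\}$ a link if $\gamma_{x,y}>e^{-\zeta}$. Links depend only on the disorder and are
shorter than $\zeta$. Different links may owe their rates to different rare configurations.
For this reason we use Proposition~\ref{prop-kink} directly.

Given a link, normalize the summands in $\gamma_{x,y}$ to a probability measure. This measure
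and its image under the hop are both bounded by $e^\zeta\mu$. Apply Jensen's inequality to
each of them and keep the larger bound. For any family of probes, this gives a vector
$p^{x,y}$ such that
\begin{equation}
\label{eq-link}
\Psi_\omega(h)\;\geq\;p^{x,y}\cdot h+\tfrac12\,|U_h(x)-U_h(y)|-T\zeta\qquad\forall\;h\;.
\end{equation}

Let $j_0=\lceil\zeta\rceil$, and let $R=R_N$ be the first scale with $R\geq20\zeta j_0^5$.

\begin{lemma}
\label{lem-cross}
For $c_0$ small, a given node of level $N$ is crossed with probability at most
$CR^de^{-\zeta}$.
\end{lemma}

\pro Grow the tree of a crossed node until all leaves are terminal. Terminal nodes have scale
at most $20\zeta$. Since $20<2^5$, there are at least $j_0$ leaves. So some subtree has $j$
leaves with $j_0\leq j<2j_0$. There are at most $CR^d$ choices for its root, and $C^j$ for the
subtree.

Let $r_a\leq20\zeta$ be the scale of the leaf $a$. Its parent is not terminal, so its region
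contains a link $\{x_a,y_a\}$ with $r_a/20\leq|x_a-y_a|<r_a$ and with $x_a$ within $3r_a$ of
the leaf. Let $\rho_a$ be the largest power of two with $\rho_a-1\leq c_1r_a$, where $c_1$ is a
small absolute constant. Let $Q_a$ be a box of side $\rho_a$ containing $x_a$. There are at
most $C^j$ choices for these boxes.

Put $t_a=(r_a/20\zeta)^{1/3}\leq1$. As $2\cdot20^{-1/3}<1$, the leaves below a node of level $i$
satisfy $\sum r_a^{1/3}\leq R_i^{1/3}$. We group the leaves $a'\neq a$ by the level $i$ of
their last common ancestor with $a$. By (\ref{eq-u}) and the separation of children,
$$
t_a\,u_a(y_a)+\sum_{a'\neq a}t_{a'}\bigl(u_a(x_{a'})+u_a(y_{a'})\bigr)\;\leq\;
Cc_1\sum_{i:\,R_i\geq r_a}\Bigl(\frac{R_i}{20\zeta}\Bigr)^{1/3}\frac{r_a}{R_i}
\;\leq\;\frac{t_a}4
$$
if $c_1$ is small enough. In the same way,
$$
\Gamma_a\;\leq\;C+C\sum_{i:\,R_i>r_a}\min\Bigl\{1,\frac{20\zeta}{R_i}\Bigr\}^{2/3}
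\;\leq\;\frac{C'}{t_a}\;.
$$
The first estimate and $u_a(x_a)\geq\frac12$ imply
$\sum_at_a|U_h(x_a)-U_h(y_a)|\geq\frac14\sum_at_a|h_a|$. Average (\ref{eq-link}) over the $j$
links, with weights proportional to $t_a$. It follows that $\omega$ has a kink with
$\theta_a=t_a/(8j)$ and $\eta=T\zeta$. By Proposition~\ref{prop-kink} this has probability at
most
$$
\prod_a\frac{C\,j\,T\zeta\,r_a}{t_a^3}\;\leq\;(C'T\zeta^3)^j\;=\;(C'c_0^3)^j\;.
$$
Summing over the choices above proves the lemma. \finpro

A cluster of links will be called small if its diameter is at most $6R$. If $x$ lies in a small
cluster, let $\hat x$ be its lexicographically smallest point. Otherwise let $\hat x=x$. By
Lemma~\ref{lem-cross}, the second case has probability at most $CR^de^{-\zeta}$.

Let $\chi$ be a Lipschitz function equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,1]$,
and set $\psi(x)=\chi(\hat x^{(1)}/L)$. For large $L$, $\psi$ equals $1$ on the left face and $0$
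on the right face. Then $N_t-\langle\psi,n(t)-n(0)\rangle$ is unchanged by exchanges with the
electrodes, and it changes by $\psi(x)-\psi(y)$ at a hop from $x$ to $y$. The subtracted term is
bounded in $t$, so (\ref{eq-var}) gives
$$
\sigma_L\;\leq\;\beta\,L^{2-d}\sum_{\{x,y\}}\gamma_{x,y}\,\bigl(\psi(x)-\psi(y)\bigr)^2\;.
$$
Links in small clusters do not contribute. For all pairs,
$|\psi(x)-\psi(y)|\leq C(|x-y|+R)/L$ and $\gamma_{x,y}\leq e^{-|x-y|}$. For pairs which are not
links, $\gamma_{x,y}\leq e^{-\zeta/2-|x-y|/2}$. Therefore
$$
\EE(\sigma_L)\;\leq\;C\beta R^2\bigl(e^{-\zeta/2}+R^de^{-\zeta}\bigr)\;.
$$
As $R\leq C\beta^2$, the proof is complete. \finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{Proof of Lemma~\ref{lem-pot}}
\label{app-pot}

We smear the charges over spheres and use the maximum principle, a device familiar for Coulomb
ground states (see {\it e.g.} \cite{LRY}). By the symmetry
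$(n,b,\phi)\mapsto(1-n,1-b,-\phi)$ it suffices to bound $\mu(e^{V_x})$.

Let $\tilde J=J+4\,{\rm Id}$ and $\tilde\phi_x=\phi_x-2+4b_x$, so that
$|\tilde\phi_x|\leq W+2$. For $q\in[\kappa,\infty)^\Lambda$, let $\mu_q$ and $Z_q$ be the Gibbs
measure and the partition function of
$$
\langle\tilde\phi,n\rangle+\tfrac12\langle n-q,\tilde J(n-q)\rangle\;,
$$
and put $\tilde V=\tilde J(n-q)$. For $q=b$ one has $\mu_q=\mu$ and $|\tilde V_x-V_x|\leq4$.
View $\Lambda$ as a subset of $\RR^3$, also when $d=2$, and define
$$
v_q(z)\;=\;\sum_{y\in\Lambda}\frac{\mu_q(n_y)-q_y}{\max\{|z-y|,\frac14\}}\;,\qquad
M\;=\;\sup_{q\in[\kappa,\infty)^\Lambda}\;\sup_{z\in\RR^3}\;v_q(z)\;<\;\infty\;.
$$
Thus $v_q$ is the Newtonian potential of charges spread over spheres of radius $\frac14$, and
$v_q(x)=\mu_q(\tilde V_x)$ for $x\in\Lambda$. Since
$T\,\partial\ln Z_q/\partial q_x=\mu_q(\tilde V_x)\leq M$,
\begin{equation}
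\label{eq-expmom}
\mu_q\bigl(e^{\tilde V_x}\bigr)\;=\;e^{2T}\,Z_{q+Te_x}/Z_q\;\leq\;e^{M+1}\;.
\end{equation}
It remains to bound $M$, and we may assume $M>2W+8$.

Choose $q$ with $\max v_q\geq M-1$. The function $v_q$ vanishes at infinity and is subharmonic off
the positively charged spheres. So its maximum is attained at a point $z$ on the sphere around a
site $x$ with $\mu_q(n_x)>q_x\geq\kappa$. Let $v$ be $v_q$ without the term $y=x$, which lies
between $0$ and $4$. Then $M-v$ is nonnegative and harmonic in the open ball of radius $\frac34$
around $x$, and $M-v(z)\leq5$. Harnack's inequality yields
$\mu_q(\tilde V_x)\geq v(x)\geq M-C$.

By (\ref{eq-expmom}), $\mu_q((\tilde V_x-M)^+)\leq e$. Hence $\mu_q((M-\tilde V_x)^+)\leq C$, and
so $\mu_q(\tilde V_x\leq M/2)\leq C/M$. On the other hand, if $n_x=1$ and $\tilde V_x>M/2$, then
removing the electron at $x$ lowers the energy by $\tilde\phi_x+\tilde V_x-2\geq M/2-W-4$. It
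follows that
$$
\kappa\;\leq\;\mu_q(n_x)\;\leq\;\frac CM+e^{-(M/2-W-4)/T}\;,
$$
which bounds $M$ in terms of $W$ and $\kappa$. \finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{DFGW}

\bibitem[AW]{AW} M. Aizenman, J. Wehr, {\it Rounding effects of quenched randomness on
first-order phase transitions}, Commun. Math. Phys. {\bf 130}, 489--528 (1990).

\bibitem[AHL]{AHL} V. Ambegaokar, B. I. Halperin, J. S. Langer, {\it Hopping conductivity in
disordered systems}, Phys. Rev. B {\bf 4}, 2612--2620 (1971).

\bibitem[DFGW]{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein, W. D. Wick, {\it An invariance
principle for reversible Markov processes. Applications to random motions in random
environments}, J. Stat. Phys. {\bf 55}, 787--855 (1989).

\bibitem[Efr]{Efr} A. L. Efros, {\it Coulomb gap in disordered systems}, J. Phys. C {\bf 9},
2021--2030 (1976).

\bibitem[ES]{ES} A. L. Efros, B. I. Shklovskii, {\it Coulomb gap and low temperature
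conductivity of disordered systems}, J. Phys. C {\bf 8}, L49--L51 (1975).

\bibitem[Fag]{Fag} A. Faggionato, {\it Mott's law for the v.r.h. random resistor network and for
Mott's random walk}, arXiv:2301.06318.

\bibitem[FH]{FH} A. Faggionato, I. Hartarsky, {\it Crossings and diffusion in Poisson driven
marked random connection models}, arXiv:2507.03965.

\bibitem[FM]{FM} A. Faggionato, P. Mathieu, {\it Mott law as upper bound for a random walk in a
random environment}, Commun. Math. Phys. {\bf 281}, 263--286 (2008).

\bibitem[FSS]{FSS} A. Faggionato, H. Schulz-Baldes, D. Spehner, {\it Mott law as lower bound for
a random walk in a random environment}, Commun. Math. Phys. {\bf 263}, 21--64 (2006).

\bibitem[Gou]{Gou} J.-B. Gou\'er\'e, {\it Subcritical regimes in the Poisson Boolean model of
continuum percolation}, Ann. Probab. {\bf 36}, 1209--1220 (2008).

\bibitem[Gut]{Gut} C. E. Guti\'errez, {\it The Monge--Amp\`ere Equation} (Birkh\"auser, Boston,
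2001).

\bibitem[LRY]{LRY} E. H. Lieb, N. Rougerie, J. Yngvason, {\it Local incompressibility estimates
for the Laughlin phase}, Commun. Math. Phys. {\bf 365}, 431--470 (2019).

\bibitem[Min]{Min} N. Minami, {\it Local fluctuation of the spectrum of a multidimensional
Anderson tight binding model}, Commun. Math. Phys. {\bf 177}, 709--725 (1996).

\bibitem[MW]{MW} M. M\"uller, M. Wyart, {\it Marginal stability in structural, spin, and electron
glasses}, Annu. Rev. Condens. Matter Phys. {\bf 6}, 177--200 (2015).

\bibitem[Pol]{Pol} M. Pollak, {\it Effect of carrier-carrier interactions on some transport
properties in disordered semiconductors}, Discuss. Faraday Soc. {\bf 50}, 13--19 (1970).

\bibitem[POF]{POF} M. Pollak, M. Ortu\~no, A. Frydman, {\it The Electron Glass} (Cambridge
University Press, Cambridge, 2013).

\bibitem[Rat]{Rat} B. R\'ath, {\it A short proof of the phase transition for the vacant set of
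random interlacements}, Electron. Commun. Probab. {\bf 20}, no. 3 (2015).

\bibitem[SE]{SE} B. I. Shklovskii, A. L. Efros, {\it Electronic Properties of Doped
Semiconductors} (Springer, Berlin, 1984).

\bibitem[Weg]{Weg} F. Wegner, {\it Bounds on the density of states in disordered systems},
Z. Phys. B {\bf 44}, 9--15 (1981).

\bibitem[ZS]{ZS} J. Zhang, B. I. Shklovskii, {\it Density of states and conductivity of a granular
metal or an array of quantum dots}, Phys. Rev. B {\bf 70}, 115317 (2004).

\end{thebibliography}

\end{document}
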